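\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\title{Lipschitz Solutions of Elliptic Equations and Systems in Three Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A solution of a uniformly elliptic equation $a^{ij}(x)D_{ij}u=0$ has continuous gradient in two variables, while in four variables its gradient can be bounded and discontinuous. We settle the case of three variables by constructing Lipschitz $W^{2,3}$ solutions whose gradients are discontinuous everywhere, and smooth entire solutions with bounded gradient and no linear blow-down. The second construction also works for a quasilinear system with two components and smooth coefficients.
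\end{abstract}

\section{Introduction}

In the regularity theory of a quasilinear elliptic problem, one usually bounds the gradient first and then tries to show that it is continuous. We will study the second step, both for linear equations
\begin{equation}
a^{ij}(x)D_{ij}u=0 \label{linear}
\end{equation}
in $n$ variables, with measurable, uniformly elliptic coefficients, and for systems
\begin{equation}
a^{ij}(DU)D_{ij}U=0 \label{system}
\end{equation}
with smooth, uniformly elliptic coefficients, where $U$ takes values in $\R^{N}$. Each component of a solution of (\ref{system}) satisfies an equation of the form (\ref{linear}). The local question is whether a Lipschitz solution must be $C^{1}$. The global question is whether an entire solution with bounded gradient must be affine, or at least have a linear \emph{blow-down} (a locally uniform limit of $u(R_{k}x)/R_{k}$ with $R_{k}\rightarrow\infty$).

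When $n=2$, both questions have positive answers by the H\"older gradient estimate of Morrey and Nirenberg (see \cite{Ni}, or chapter 12 of \cite{GT}). The same is true for (\ref{system}) when $N=1$, by the estimate of Ladyzhenskaya and Ural'tseva (chapter 13 of \cite{GT}). When $n\geq4$ there are counterexamples which are homogeneous of degree one. The best known is the cone of Lawson and Osserman \cite{LO}, which solves the minimal surface system with $n=4$ and $N=3$.

In three variables there can be no such cone. Han, Nadirashvili and Yuan \cite{HNY}, extending work of Alexandrov \cite{Al}, proved that solutions of (\ref{linear}) in $\R^{3}$ which are homogeneous of degree one are linear. For the minimal surface system, where the monotonicity formula makes blow-downs homogeneous, the global question has a positive answer when $n=3$ (see \cite{Ba} and \cite{FC}). On the other hand, Safonov \cite{Sa} found solutions of (\ref{linear}) in $\R^{3}$ which are homogeneous of degree less than one, and so are not Lipschitz. Mooney and Savin \cite{MS} found singular Lipschitz minimizers from $\R^{3}$ to $\R^{2}$, but for a system which couples the second derivatives of the components.

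Whether entire solutions of (\ref{linear}) in $\R^{3}$ with bounded gradient are affine is listed as an open question in Remark 2.1 of \cite{Mo}. We should point out that the letter of this question can be met by a solution of Safonov's type, rounded off near the origin, because its gradient decays at infinity. However, the only blow-down of such a solution is zero, so it does not show whether the theorem of \cite{HNY} survives when homogeneity is replaced by a Lipschitz bound. It is this scale invariant problem that we will solve.

We will prove that, for small $\tau>0$, the map $U_{*}:\R^{3}\rightarrow\C=\R^{2}$ given by
\begin{equation}
U_{*}(x)=(x_{1}+ix_{2})\,|x|^{i\tau}\,e^{-2\tau x_{3}/|x|},\qquad U_{*}(0)=0, \label{spiral}
\end{equation}
solves a system of the form (\ref{system}) away from the origin, and is a blow-down of a smooth entire solution of the same system with bounded gradient (Theorem \ref{systemthm}). For linear equations even partial regularity fails: the gradient of a Lipschitz $W^{2,3}$ solution can fill out a whole ball on every open set (Theorem \ref{linearthm}). It follows that the two classical cases $n=2$ and $N=1$ are the only ones in which every system (\ref{system}) has a H\"older gradient estimate (Theorem \ref{allthm}).

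As in \cite{Sa}, we construct the solution first and obtain the coefficients from its Hessian. The factor $|x|^{i\tau}$ comes from the familiar logarithmic spiral map of the plane, and the work lies in showing that a suitable dependence on $x_{3}$ makes this map solve an elliptic equation. We make no claim about fully nonlinear equations $F(D^{2}u)=0$ in three variables, except that regularity of their $C^{1,1}$ solutions cannot be deduced merely from the fact that each first derivative is a Lipschitz solution of (\ref{linear}).

\section{Preliminaries}

We write $B$ for the open unit ball in $\R^{3}$. Until section \ref{others}, all matrices are symmetric and $3\times3$, with the Euclidean norm, and we identify a real or complex matrix with its quadratic form on $\R^{3}$. We put $A:M=A^{ij}M_{ij}$, summing over repeated indices.

For $K>1$, let $\mathcal{C}_{K}$ be the set of real matrices whose eigenvalues $\lambda_{1}\leq\lambda_{2}\leq\lambda_{3}$ satisfy
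\[
\lambda_{1}<0<\lambda_{3},\qquad \lambda_{3}<K|\lambda_{1}|,\qquad |\lambda_{1}|<K\lambda_{3}.
\]
This is an open cone, invariant under rotations. It is connected, since the set of allowed triples of eigenvalues is convex and $SO(3)$ is connected. For a non-zero $M\in\overline{\mathcal{C}}_{K}$, with positive and negative parts $M^{\pm}\geq0$, the matrix
\begin{equation}
A(M)=I+\frac{(\tr M)^{+}}{|M^{-}|^{2}}M^{-}+\frac{(\tr M)^{-}}{|M^{+}|^{2}}M^{+} \label{coeff}
\end{equation}
satisfies $A(M):M=0$ and $I\leq A(M)\leq2KI$. We set $A(0)=I$. Thus any function whose Hessian lies in $\overline{\mathcal{C}}_{K}$ almost everywhere solves an equation (\ref{linear}) with ellipticity ratio at most $2K$.

For a complex valued function, one matrix of coefficients has to serve for both the real and the imaginary part. We will call a complex matrix $Q$ a \emph{saddle} if $\re(\lambda Q)$ has a negative eigenvalue for every non-zero $\lambda\in\C$. Changing the sign of $\lambda$ shows that $\re(\lambda Q)$ then has a positive eigenvalue too. We denote the set of saddles by $\mathcal{S}$.

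\begin{lemma}\label{algebra}
The set $\mathcal{S}$ is open, and there is a smooth map $\mathcal{A}$ from $\mathcal{S}$ to the real positive definite matrices such that $\mathcal{A}(Q):Q=0$ for every $Q\in\mathcal{S}$.
\end{lemma}

\begin{proof}
It is enough to test the definition on the compact set $|\lambda|=1$, so $\mathcal{S}$ is open. Fix $Q\in\mathcal{S}$. The largest eigenvalue of $\re(\lambda Q)$ is at least a positive multiple of $|\lambda|$, so the function $\lambda\mapsto\tr\exp\re(\lambda Q)$ attains its minimum at some $\lambda_{0}$. The vanishing of its derivative there says that the positive definite matrix $A=\exp\re(\lambda_{0}Q)$ has $A:Q=0$.

The matrices $\re Q$ and $\im Q$ are linearly independent. Hence, for $Q'$ near $Q$, the orthogonal projection of $A$ onto $\{\re Q',\im Q'\}^{\perp}$ is positive definite and depends smoothly on $Q'$. This defines $\mathcal{A}$ locally. Both required properties are preserved by convex combinations, so a partition of unity defines $\mathcal{A}$ on all of $\mathcal{S}$.
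\end{proof}

\section{Hessian Estimate}\label{hessian}

On $\R^{3}\setminus\{0\}$ we will use the notation
\[
z=x_{1}+ix_{2},\quad r=|x|,\quad t=\log r,\quad y=x/r,\quad c=y_{3},\quad \zeta=z/r,\quad s=|\zeta|,
\]
so that $s^{2}+c^{2}=1$. Given smooth real functions $f(t)$ and $\omega(t)>0$, we define
\begin{equation}
H=f+2ic\,\omega,\qquad W=zH,\qquad \mu=\dot{\omega}/\omega,\qquad \theta=\dot{f}/\omega, \label{ansatz}
\end{equation}
where a dot means $d/dt$. We will show that $D^{2}W$ is a saddle as long as $(\mu,\theta)$ moves slowly in the set
\[
\Gamma=\{(\mu,1)\;|\;0\leq\mu\leq1\}\cup\{(1,\theta)\;|\;0\leq\theta\leq1\}.
\]
The end $(0,1)$ of this arc corresponds to $W=z(\log r+2ix_{3}/r)$, and the end $(1,0)$ to the polynomial $W=2izx_{3}$. By travelling along $\Gamma$ we will be able to join these two functions, in either order.

For $v\in\R^{3}$, put $v'=v_{1}+iv_{2}$, $\xi=v\cdot y$ and $\eta=v_{3}-c\xi$. Then
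\begin{align*}
rDt(v)&=\xi, & r^{2}D^{2}t(v,v)&=|v|^{2}-2\xi^{2},\\
rDc(v)&=\eta, & r^{2}D^{2}c(v,v)&=-2\xi\eta-c(|v|^{2}-\xi^{2}).
\end{align*}
We also have $\ddot{f}=\omega(\mu\theta+\dot{\theta})$ and $\ddot{\omega}=\omega(\mu^{2}+\dot{\mu})$. Writing $\alpha=\theta+2i\mu c$, the chain rule gives
\begin{align}
\frac{r}{\omega}DH(v)&=\alpha\xi+2i\eta, \label{DH}\\
\frac{r}{\omega}D^{2}W(v,v)&=q(v)+\zeta(\dot{\theta}+2ic\dot{\mu})\xi^{2}, \label{D2W}
\end{align}
where $q$ is the following quadratic form, which depends only on $y$, $\mu$ and $\theta$:
\[
q(v)=2v'(\alpha\xi+2i\eta)+\zeta\left[(\mu-1)(\alpha\xi^{2}+4i\xi\eta)+(\alpha-2ic)(|v|^{2}-\xi^{2})\right].
\]
We claim that $q\in\mathcal{S}$ for all $y\in S^{2}$ and $(\mu,\theta)\in\Gamma$.

Suppose first that $\mu=1$ and $0\leq\theta\leq1$. For vectors with $v_{3}=1$ and $|v'|=1$ we get
\[
q(v)=4iv'+\theta\left[2v'\xi+\zeta(2-\xi^{2})\right],
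\]
and the second term has modulus at most $2|\xi|+2-\xi^{2}\leq3$. Given $\lambda$ with $|\lambda|=1$, we choose $v'$ so that $i\lambda v'=-1$. Then $\re(\lambda q(v))\leq-1$, as required.

Now suppose that $\theta=1$, and put $b=2\mu\in[0,2]$, so that $\alpha=1+ibc$. If $s=0$ then $q(v)=\pm2\alpha v'v_{3}$, which takes every complex value and is therefore a saddle. So we assume that $s>0$. Rotating $y$ and $v$ together about the $x_{3}$-axis multiplies $q(v)$ by a constant of modulus one, so we may take $y=(s,0,c)$. We restrict $q$ to the line
\[
v=\xi y+(-c,1,s),\qquad \xi\in\R,
\]
on which $v'=s\xi-c+i$, $\eta=s$ and $|v|^{2}-\xi^{2}=2$. This gives
\[
q=s(1+\mu)\alpha\xi^{2}+2\left[(i-c)\alpha+ibs^{2}\right]\xi+2s(\alpha-2-4ic).
\]
With $d=|\alpha|^{2}+bs^{2}\geq|\alpha|^{2}\geq1$, it follows that
\begin{align*}
\re(\bar{\alpha}q)&=s(1+\mu)|\alpha|^{2}\xi^{2}+2c(b^{2}s^{2}-|\alpha|^{2})\xi-2s\left[1+bc^{2}(4-b)\right],\\
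\im(\bar{\alpha}q)&=2d\xi-4sc(2-b).
\end{align*}
The imaginary part vanishes at $\xi_{0}=2sc(2-b)/d$. At this point, using $|\alpha|^{2}\leq d$ in the quadratic term, we find
\begin{align*}
\frac{1}{s}\re(\bar{\alpha}q)
&\leq\frac{2c^{2}(2-b)}{d}\left[(4-b^{2})s^{2}+2b^{2}s^{2}-2|\alpha|^{2}\right]-2-2bc^{2}(4-b)\\
&=\frac{2c^{2}(2-b)}{d}\left[2-4c^{2}+b^{2}(1-3c^{2})\right]-2-2bc^{2}(4-b)\\
&\leq1+2bc^{2}-2-4bc^{2}\\
&\leq-1.
\end{align*}
For the third line we used $0\leq(2-b)/d\leq2$, $2c^{2}(2-4c^{2})\leq1/2$ and $b(2-b)\leq1$.

Suppose that $k_{1}\re(\bar{\alpha}q)+k_{2}\im(\bar{\alpha}q)\geq0$ along the whole line, for some real $k_{1}$ and $k_{2}$. Taking $\xi=\xi_{0}$ gives $k_{1}\leq0$, and letting $\xi\rightarrow\infty$ gives $k_{1}\geq0$. So $k_{1}=0$, and then $k_{2}=0$ because $\im(\bar{\alpha}q)$ changes sign. This proves the claim.

As $y$ ranges over $S^{2}$ and $(\mu,\theta)$ over $\Gamma$, the forms $q$ make up a compact subset of the open set $\mathcal{S}$. Some closed neighbourhood $\mathcal{K}$ of this subset is still a compact subset of $\mathcal{S}$. The last term in (\ref{D2W}) has norm at most $|\dot{\theta}|+2|\dot{\mu}|$, so we have proved the following.

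\begin{proposition}\label{saddleprop}
There exist $\epsilon_{0}>0$ and a compact set $\mathcal{K}\subset\mathcal{S}$ with this property. If $W$ is given by (\ref{ansatz}), then $(r/\omega)D^{2}W\in\mathcal{K}$ at every point where $(\mu,\theta)\in\Gamma$ and $|\dot{\mu}|+|\dot{\theta}|\leq\epsilon_{0}$.
\end{proposition}

\section{A Counterexample for Systems in $\R^{3}$}\label{systems}

Our entire solution will be $U=ze^{i\tau H}$, for a suitable $H$ and a small $\tau$. Proposition \ref{saddleprop} and Lemma \ref{algebra} will provide coefficients depending on $x$, and we then have to show that these can be written as smooth functions of $DU$.

Fix a smooth path $\gamma=(\gamma_{1},\gamma_{2}):(-\infty,0]\rightarrow\Gamma$, pausing at the corner of $\Gamma$, such that $\gamma(\sigma)=(1,0)$ for $\sigma\leq-2$, $\gamma(\sigma)=(-\sigma,1)$ for $\sigma$ near $0$, and $\gamma_{1}(\sigma)>0$ for $\sigma<0$. For a small $\epsilon>0$, define $\omega$ and $f$ by
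\[
\dot{\omega}=\gamma_{1}(\epsilon\log\omega)\,\omega,\qquad \dot{f}=\gamma_{2}(\epsilon\log\omega)\,\omega,
\]
with $\omega=e^{t}$ and $f=0$ for $t\leq-2/\epsilon$. Then $\omega$ increases strictly from $0$ to $1$ as $t$ runs through $\R$. For large $t$, $\log\omega$ is a constant multiple of $e^{-\epsilon t}$, so $f-t$ tends to a finite limit $f_{\infty}$. Also,
\begin{equation}
(\mu,\theta)=\gamma(\epsilon\log\omega),\qquad(\dot{\mu},\dot{\theta})=\epsilon\mu\,\gamma'(\epsilon\log\omega), \label{path}
\end{equation}
so Proposition \ref{saddleprop} applies when $\epsilon$ is small. Near the origin $H=2ix_{3}$, and so $H$ is smooth on $\R^{3}$.

The map $x\mapsto X=\omega y$ is a diffeomorphism from $\R^{3}$ onto $B$, equal to the identity near the origin. By (\ref{DH}), (\ref{D2W}) and (\ref{path}), each of the quantities
\begin{equation}
\im H=2X_{3},\qquad zDH,\qquad \frac{r}{\omega}D^{2}W,\qquad \frac{r}{\omega}\,zDH\otimes DH \label{list}
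\end{equation}
is a function of $X$ which extends smoothly to the \emph{closed} ball $\bar{B}$. On $\partial B$ we have $\omega=1$, $(\mu,\theta)=(0,1)$ and $\dot{\mu}=\dot{\theta}=0$. Therefore the boundary values of (\ref{list}) at $X=x/r$ are exactly the values at $x$ of the corresponding quantities for
\[
H_{*}=\log r+2ic,
\]
which is the case $f=t$, $\omega=1$ of (\ref{ansatz}). Note that $ze^{i\tau H_{*}}$ is the map $U_{*}$ in (\ref{spiral}).

The next lemma will allow us to recover $X$ from first derivatives. We write $H_{3}=D_{3}H$ and $H_{z}=(D_{1}H-iD_{2}H)/2$.

\begin{lemma}\label{embed}
If $\epsilon$ is small enough, then $E_{0}=(zH_{3},\,\im(H+zH_{z}))$, regarded as a function of $X$, is a smooth embedding of $\bar{B}$ into $\C\times\R$.
\end{lemma}

\begin{proof}
Since $H$ is invariant under rotations about the $x_{3}$-axis, we have $2zH_{z}=DH(x_{1},x_{2},0)$, which equals $\omega s^{2}(\alpha-2ic)$ by (\ref{DH}). Similarly $zH_{3}=\omega\zeta(\alpha c+2is^{2})$. Hence $E_{0}=\omega P(y)$, where
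\[
P(y)=(\zeta\beta,\,h),\qquad \beta=\theta c+2i\left(\mu+(1-\mu)s^{2}\right),\qquad h=c\left(2-(1-\mu)s^{2}\right).
\]
We first show that, for fixed $(\mu,\theta)\in\Gamma$, the map $\nu=P/|P|$ is a diffeomorphism of $S^{2}$. If $\im\beta=0$ then $\mu=s=0$ and $\re\beta=\pm1$, so $\beta$ never vanishes. As a function of $c$, $h$ is odd and $h'=2-(1-\mu)(1-3c^{2})\geq1$. In particular $P\neq0$. Next, $|\zeta\beta|^{2}=g(s^{2})$, where
\[
g(\ell)=\ell\left[\theta^{2}(1-\ell)+4(\mu+(1-\mu)\ell)^{2}\right].
\]
For $0\leq\ell\leq1$ we have $g'(\ell)\geq\theta^{2}(1-2\ell)+4(\mu+(1-\mu)\ell)^{2}$. This is at least $3$ if $\mu=1$, and at least $1-2\ell+4\ell^{2}>0$ if $\theta=1$. Thus
\[
\frac{d}{dc}\,\frac{h}{\sqrt{g(1-c^{2})}}=\frac{h'}{g^{1/2}}+\frac{c\,h\,g'}{g^{3/2}}>0\qquad\text{for }-1<c<1,
\]
and $h/\sqrt{g}$, the tangent of the latitude of $\nu$, runs from $-\infty$ to $\infty$. Since $\nu$ commutes with rotations about the axis, it is a diffeomorphism of the sphere with its poles removed. It fixes the poles, and its differential there is multiplication by $\beta/|P|\neq0$. So $\nu$ is a diffeomorphism of $S^{2}$.

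Now take $(\mu,\theta)=\gamma(\sigma)$, and write $\nu=\nu_{\sigma}(y)$ and $|P|=\rho(\sigma,\nu)$. The function $\rho$ is smooth, positive, and independent of $\sigma$ for $\sigma\leq-2$. On $\bar{B}\setminus\{0\}$, the map $E_{0}$ is the diffeomorphism $\omega y\mapsto\omega\,\nu_{\epsilon\log\omega}(y)$ followed by
\[
\omega\nu\mapsto\omega\,\rho(\epsilon\log\omega,\nu)\,\nu.
\]
The latter map preserves rays and has radial derivative $\rho+\epsilon\,\partial\rho/\partial\sigma$, which is positive for small $\epsilon$. So $E_{0}$ is a non-vanishing injective immersion on $\bar{B}\setminus\{0\}$. Near the origin it is the linear isomorphism $X\mapsto(2i(X_{1}+iX_{2}),2X_{3})$.
\end{proof}

From now on $\epsilon$ is fixed so that both Proposition \ref{saddleprop} and Lemma \ref{embed} apply. We regard the gradient of a map from $\R^{3}$ to $\C=\R^{2}$ as a point $p\in\C^{3}$.

\begin{theorem}\label{systemthm}
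For every sufficiently small $\tau>0$ there is a smooth, real, positive definite matrix function $a^{ij}(p)$ on $\C^{3}$, equal to the identity outside a compact set, for which the following statements hold.
\begin{itemize}
\item[(i)] The map $U_{*}$ in (\ref{spiral}) is Lipschitz on $\R^{3}$, solves (\ref{system}) on $\R^{3}\setminus\{0\}$, and is not differentiable at the origin.
\item[(ii)] The system (\ref{system}) has a smooth solution $U:\R^{3}\rightarrow\R^{2}$ with bounded gradient, whose blow-downs are exactly the maps $e^{i\psi}U_{*}$ for $\psi\in\R$.
\end{itemize}
In particular, $u=\re U$ is a smooth entire solution of a uniformly elliptic equation (\ref{linear}) in $\R^{3}$ with smooth coefficients, and it has bounded gradient and no linear blow-down.
\end{theorem}

\begin{proof}
Let $U=ze^{i\tau H}$. Then
\begin{equation}
DU=e^{i\tau f}\,G_{\tau}(X),\qquad D^{2}U=i\tau e^{i\tau H}\,\frac{\omega}{r}\,Q_{\tau}(X), \label{DU}
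\end{equation}
where
\[
G_{\tau}=e^{-\tau\im H}(Dz+i\tau zDH),\qquad Q_{\tau}=\frac{r}{\omega}\left(D^{2}W+i\tau zDH\otimes DH\right).
\]
By (\ref{list}), $G_{\tau}$ and $Q_{\tau}$ are smooth on $\bar{B}$, and so $DU$ is bounded. Proposition \ref{saddleprop} and continuity give $Q_{0}(\bar{B})\subset\mathcal{K}$. Hence $Q_{\tau}(\bar{B})\subset\mathcal{S}$ for small $\tau$.

On the open set of $p\in\C^{3}$ where $p_{z}=(p_{1}-ip_{2})/2$ is non-zero, define
\[
J(p)=\left(\frac{p_{3}}{i\tau p_{z}},\;-\frac{1}{\tau}\log|p_{z}|\right).
\]
This map is smooth, and $J(e^{i\psi}p)=J(p)$ for real $\psi$. For small $\tau$, the composition $E_{\tau}=J\circ G_{\tau}$ is defined on $\bar{B}$ and is given by
\[
E_{\tau}=\left(\frac{zH_{3}}{1+i\tau zH_{z}},\;\im H-\frac{1}{\tau}\log|1+i\tau zH_{z}|\right).
\]
As $\tau\rightarrow0$ this converges to $E_{0}$ in $C^{1}(\bar{B})$. Embeddings of $\bar{B}$ form an open set in $C^{1}$, so by Lemma \ref{embed} we may assume that $E_{\tau}$ is an embedding.

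The function $\mathcal{A}\circ Q_{\tau}\circ E_{\tau}^{-1}$ is then smooth on the compact smooth domain $E_{\tau}(\bar{B})$. We extend it to a smooth positive definite matrix function $\tilde{a}$ on an open neighbourhood $V$ of this domain. The compact set
\[
\Sigma=\{e^{i\psi}G_{\tau}(X)\;|\;\psi\in\R,\ X\in\bar{B}\}
\]
is contained in the open set $J^{-1}(V)$. Choose a smooth function $0\leq\chi\leq1$, with compact support in $J^{-1}(V)$ and equal to $1$ on $\Sigma$, and set
\[
a=\chi\,(\tilde{a}\circ J)+(1-\chi)I.
\]
This is smooth, positive definite and equal to $I$ outside a compact set, so it is uniformly elliptic. By construction,
\begin{equation}
a(e^{i\psi}G_{\tau}(X)):Q_{\tau}(X)=\mathcal{A}(Q_{\tau}(X)):Q_{\tau}(X)=0 \label{solves}
\end{equation}
for all $\psi\in\R$ and $X\in\bar{B}$. By (\ref{DU}), $U$ solves (\ref{system}).

The formulas (\ref{DU}) also hold for $U_{*}$ away from the origin, with $H=H_{*}$, $f=t$, $\omega=1$ and $X=x/r$. So $U_{*}$ is Lipschitz and, by (\ref{solves}), solves the same system there. Since $\re(e^{i\psi}U_{*})(r,0,0)=r\cos(\psi+\tau\log r)$, none of the functions $\re(e^{i\psi}U_{*})$ is differentiable at the origin.

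Finally, $H(Rx)-\log R-f_{\infty}\rightarrow H_{*}(x)$ locally uniformly on $\R^{3}\setminus\{0\}$ as $R\rightarrow\infty$. Both $|U|$ and $|U_{*}|$ are at most $e^{2\tau}|x|$, and so
\[
R^{-1}U(Rx)-e^{i\tau(\log R+f_{\infty})}U_{*}(x)\rightarrow0
\]
locally uniformly on $\R^{3}$. This identifies the blow-downs. For the last statement we take the coefficients $a^{ij}(DU(x))$.
\end{proof}

The coefficients $a(DU_{*})=\mathcal{A}(Q_{\tau}(x/r))$ are homogeneous of degree zero, and $U_{*}$ is homogeneous of degree $1+i\tau$. So the theorem of \cite{HNY} does not extend to complex degrees with real part one.\footnote{If $i\tau$ is replaced by a small negative number, the Hessian of $U$ is still a multiple of a matrix in a compact subset of $\mathcal{S}$. This gives smooth entire solutions of (\ref{linear}) with sublinear growth, which are the solutions of Safonov's type mentioned in the introduction.}

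\section{A Counterexample for Linear Equations in $\R^{3}$}

When the coefficients are allowed to depend on $x$, we can put singularities everywhere. We will stay in the class $W^{2,3}$, where the maximum principle holds for measurable coefficients and the notion of solution is unambiguous. The idea is to use the logarithm in $H_{*}$ to move the gradient a long way, slowly, over many scales. As in the classical proof that a point has zero $3$-capacity in $\R^{3}$, this costs very little in $W^{2,3}$.

Since $\mathcal{K}$ is a compact set of saddles, we can fix $K_{0}>1$ such that $\re Q\in\mathcal{C}_{K_{0}}$ for all $Q\in\mathcal{K}$. We also fix a smooth path in $\Gamma$ from $(0,1)$ to $(1,0)$, which is constant near its ends and satisfies $|\dot{\mu}|+|\dot{\theta}|\leq\epsilon_{0}$. Let $L$ be the length of its parameter interval.

Given $\ell\geq0$, we define $(\mu,\theta)(t)$ as follows. It follows the fixed path on $[-L,0]$, equals $(0,1)$ on $[-L-\ell,-L]$, follows the reversed path on $[-2L-\ell,-L-\ell]$, and equals $(1,0)$ for all other $t$. We solve $\dot{\omega}=\mu\omega$ and $\dot{f}=\theta\omega$ with $\omega(0)=1$ and $f(0)=0$, and put
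\[
w=\re W=x_{1}f-2x_{2}c\,\omega.
\]
On $[-L-\ell,-L]$ the function $\omega$ is a positive constant $\omega_{0}$, independent of $\ell$. Therefore
\[
T:=\int_{-\infty}^{0}\theta\omega\,dt=T_{0}+\omega_{0}\ell\qquad\text{and}\qquad\int_{-\infty}^{0}\omega\,dt\leq CT,
\]
where $T_{0}>0$, and the various constants denoted by $C$, do not depend on $\ell$.

Outside $B$ we have $w=-2x_{2}x_{3}$. Near the origin, $w+Tx_{1}$ is a non-zero multiple of $x_{2}x_{3}$. So $w$ is smooth, and $D^{2}w\in\mathcal{C}_{K_{0}}$ everywhere by Proposition \ref{saddleprop}. In $B$ we have $-T\leq f\leq0$ and $\omega\leq1$, while (\ref{DH}) and (\ref{D2W}) give $|Dw-fe_{1}|\leq C\omega$ and $|D^{2}w|\leq C\omega/r$. Thus for every $T\geq T_{0}$ we have a function $w=w_{T}$ as above with
\begin{equation}
Dw_{T}(0)=-Te_{1},\quad \sup_{B}\operatorname{dist}(Dw_{T},[-Te_{1},0])\leq C,\quad \int_{B}|D^{2}w_{T}|^{3}\,dx\leq CT. \label{block}
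\end{equation}

\begin{lemma}\label{insert}
Let $K\geq K_{0}$, and let $G\subset\R^{3}$ be open and convex. Suppose that $u$ is smooth on a ball $B'$ with centre $x_{0}$, and that $D^{2}u\in\mathcal{C}_{K}$ and $Du\in G$ on $B'$. Given $p\in G$ and $\kappa>0$, there is a smooth function $\tilde{u}$ with $D^{2}\tilde{u}\in\mathcal{C}_{K}$ and $D\tilde{u}\in G$ on $B'$, such that $\tilde{u}-u$ has compact support in $B'$, $\|\tilde{u}-u\|_{W^{2,3}}<\kappa$ and $D\tilde{u}(x_{0})=p$.
\end{lemma}

\begin{proof}
Let $p_{0}=Du(x_{0})$ and $M=D^{2}u(x_{0})$. There is nothing to prove if $p=p_{0}$. Otherwise, after a rigid motion, we may assume that $x_{0}=0$ and $p-p_{0}=-ke_{1}$ with $k>0$. We make three changes to $u$, each in a ball of radius $\delta$ about the origin. The radius is chosen afresh each time, after the previous change has been made.

First, let $\Pi$ be the second order Taylor polynomial of $u$ at the origin, and let $\chi\in C^{\infty}_{c}(B)$ equal $1$ near the origin. We add $\chi(x/\delta)(\Pi-u)$ to $u$. This term is $O(\delta)$ in $C^{2}$, so for small $\delta$ the conditions on the Hessian and gradient are preserved. The function now equals $u(0)+p_{0}\cdot x+\frac{1}{2}x\cdot Mx$ near the origin.

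Second, since $\mathcal{C}_{K}$ is open and connected, it contains a smooth path $M(\sigma)$ which equals $M$ for $\sigma\geq0$ and equals the Hessian of $-2x_{2}x_{3}$ for $\sigma\leq-1$. The function $\phi(x)=\frac{1}{2}x\cdot M(\epsilon'\log r)x$ is smooth and has Hessian $M(\epsilon'\log r)+O(\epsilon')$. We fix $\epsilon'>0$ so small that this lies in $\mathcal{C}_{K}$, and replace the quadratic term by $\delta^{2}\phi(x/\delta)$ for $r<\delta$. This change is $O(\delta)$ both in $C^{1}$ and in $W^{2,3}$. The function now equals $u(0)+p_{0}\cdot x-2x_{2}x_{3}$ near the origin.

Third, we replace $-2x_{2}x_{3}$ by $\delta^{2}w_{T}(x/\delta)$ for $r<\delta$, where $T=k/\delta$. The Hessian stays in $\mathcal{C}_{K}$. By (\ref{block}), the gradient at the origin becomes $p$, and for $r<\delta$ the gradient lies within $C\delta$ of the segment $[p_{0},p]$, which is a compact subset of $G$. The cube of the $W^{2,3}$ norm of the change is $O(\delta^{3}(1+T))=O(\delta^{2})$. Taking each of the three radii small enough proves the lemma.
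\end{proof}

\begin{theorem}\label{linearthm}
Let $K\geq K_{0}$, let $\Omega\subset\R^{3}$ be a bounded domain, and let $G\subset\R^{3}$ be open and convex. Suppose that $u_{0}\in C^{\infty}(\bar{\Omega})$ has $D^{2}u_{0}\in\mathcal{C}_{K}$ and $Du_{0}\in G$ on $\Omega$. Then, for every $\kappa>0$, there is a function $u\in u_{0}+W^{2,3}_{0}(\Omega)$ with $\|u-u_{0}\|_{W^{2,3}}<\kappa$ such that:
\begin{itemize}
\item[(i)] $u$ solves (\ref{linear}) almost everywhere, for some measurable coefficients with $I\leq(a^{ij})\leq2KI$;
\item[(ii)] the essential range of $Du$ on every non-empty open subset of $\Omega$ is $\bar{G}$.
\end{itemize}
\end{theorem}

Taking $\Omega=G=B$ and $u_{0}=x_{1}x_{2}$, we obtain a Lipschitz solution whose gradient has no representative that is continuous at even one point. The exponent $3$ is the largest possible, because $W^{2,p}$ functions are $C^{1}$ for $p>3$.

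\begin{proof}
Let $(B_{j},p_{j},\rho_{j})$, $j\geq1$, be a list of all triples in which $B_{j}\subset\Omega$ is a ball with rational centre and radius, $p_{j}$ is a rational point of $G$, and $\rho_{j}$ is a positive rational number. Given $u_{j-1}$, we apply Lemma \ref{insert} on $B_{j}$, with $p=p_{j}$, to get $u_{j}$. The set
\[
Z_{j}=\{x\in B_{j}\;|\;|Du_{j}-p_{j}|<\rho_{j}\}
\]
is open and non-empty, so it has measure $m_{j}>0$. At the $j$-th step we can require that
\[
\|u_{j}-u_{j-1}\|_{W^{2,3}}<2^{-j}\min\left\{\kappa,\;\rho_{1}m_{1}^{1/3},\ldots,\rho_{j-1}m_{j-1}^{1/3}\right\}.
\]
Then $u_{j}$ converges in $W^{2,3}$ to some $u\in u_{0}+W^{2,3}_{0}(\Omega)$ with $\|u-u_{0}\|_{W^{2,3}}<\kappa$. Passing to a subsequence whose derivatives converge almost everywhere, we see that $D^{2}u\in\overline{\mathcal{C}}_{K}$ and $Du\in\bar{G}$ almost everywhere. So (i) holds with the coefficients $A(D^{2}u)$ given by (\ref{coeff}).

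We also have $\|Du-Du_{j}\|_{L^{3}}<\rho_{j}m_{j}^{1/3}$. Hence $|Du-Du_{j}|<\rho_{j}$ on a subset of $Z_{j}$ of positive measure, and on this subset $|Du-p_{j}|<2\rho_{j}$. Since this is true for every triple in the list, (ii) follows.
\end{proof}

The solution in the example $\Omega=G=B$ cannot be avoided by regularizing the equation. Let $a_{k}^{ij}$ be any coefficients which are smooth on $\bar{B}$, have the same ellipticity bounds, and converge to $a^{ij}$ almost everywhere. Let $v_{k}$ solve the corresponding Dirichlet problems with boundary values $x_{1}x_{2}$. Then $a_{k}^{ij}D_{ij}(u-v_{k})=(a_{k}^{ij}-a^{ij})D_{ij}u$ tends to zero in $L^{3}(B)$, so $v_{k}\rightarrow u$ uniformly by the Alexandrov maximum principle (Theorem 9.1 of \cite{GT}).

\section{Systems in Other Dimensions}\label{others}

Together with the classical estimates, Theorem \ref{systemthm} decides both of our questions for (\ref{system}), for every number of variables and components.

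\begin{theorem}\label{allthm}
For integers $n\geq2$ and $N\geq1$, the following are equivalent.
\begin{itemize}
\item[(i)] Either $n=2$ or $N=1$.
\item[(ii)] For every system (\ref{system}) with smooth, uniformly elliptic coefficients and every $\Lambda>0$, the smooth solutions on the unit ball of $\R^{n}$ with $|DU|\leq\Lambda$ have equicontinuous gradients on the concentric ball of radius $1/2$.
\item[(iii)] For every such system, each smooth solution $U:\R^{n}\rightarrow\R^{N}$ with bounded gradient is affine.
\end{itemize}
\end{theorem}

\begin{proof}
Assume (i), and normalize a solution so that $U(0)=0$. If $N=1$, Theorem 13.6 of \cite{GT} gives a uniform interior H\"older estimate for $DU$. If $n=2$, we apply the planar linear theory to each component separately, as in section 4 of \cite{Th}, and obtain such an estimate from Theorem 12.4 of \cite{GT}. This proves (ii). Applying the estimate to $U(Rx)/R$ and letting $R\rightarrow\infty$ proves (iii).

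Now let $n\geq3$ and $N\geq2$. We extend the solution $U$ of Theorem \ref{systemthm} so that it is independent of $x_{4},\ldots,x_{n}$ and has its last $N-2$ components equal to zero. It solves the system with block diagonal coefficients $\operatorname{diag}(a,I_{n-3})$, where $a$ is evaluated on the derivatives of the first two components with respect to $x_{1},x_{2},x_{3}$. Since $U$ is not affine, (iii) fails. The rescalings $U(Rx)/R$ solve the same system with the same gradient bound, and a sequence of them converges to a map which is not differentiable at the origin. So (ii) fails as well.
\end{proof}

\end{document}
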